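\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\qed{\hfill$\Box$\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\ind}{{\mathbb I}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EEE}{{\mathcal E}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\dH}{{\mathsf d}}
\newcommand{\DDD}{{\mathsf D}}
\newcommand{\exip}[1]{\big\langle #1 \big\rangle_{\!{}_\IP}}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\title{Interacting gas in a finite random tube: Fick's law at all
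densities, from Knudsen flow to Poiseuille flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the steady flow of an interacting gas through a long piece
of a stationary and ergodic random tube. The particles fly along
straight lines, leave the walls according to the cosine law, and
undergo random binary collisions, which may conserve momentum and
energy. The density, the collision rate and the interaction range
stay fixed while the length of the tube tends to infinity. The tube
is smooth and has finite horizon, the speeds lie in a compact
positive range, and the collision frequency is bounded. For arbitrary
positive reservoir densities we prove (i) that the stationary current
obeys Fick's law with a deterministic, density dependent transport
diffusion coefficient, and (ii) that the steady state is in local
equilibrium, with a profile which solves the nonlinear diffusion
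equation. The coefficient tends to the Knudsen diffusion coefficient
at low density. For isotropic momentum conserving collisions of short
range there is also a viscous regime, in which it is comparable to
the collision frequency.
\\[.3cm]\textbf{Keywords:} Fick's law, cosine law, random medium,
non-gradient system, non-equilibrium steady state, transport
diffusion coefficient
\\[.3cm]\textbf{AMS subject classifications:} 60K35.
Secondary: 60K37, 82C40, 82C70
\end{abstract}

\section{Introduction}
\label{s_intro}

The flow of a gas through a long pore depends strongly on the
pressure. At very low pressure a molecule meets only the walls, and
the current is proportional to the difference of the densities at the
two ends. At high pressure the molecules mostly meet each other, the
gas flows as a viscous fluid, and the current is proportional to the
difference of the squared densities. The passage from one regime to
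the other was measured by Knudsen~\cite{Kn}. Both laws, and
everything between them, are believed to be instances of Fick's law
with a density dependent \emph{transport diffusion coefficient}
$\DDD(\rho)$.

Comets, Popov, Sch\"utz and Vachkovskaia~\cite{CPSV} treated the gas
without collisions. Building on~\cite{CPSV1,CPSV2}, they proved
Fick's law in a random tube and showed that the transport diffusion
coefficient equals the self-diffusion coefficient of the Knudsen
billiard. Their proof rests on the fact that the steady state of
independent particles is an explicit Poisson process. As they point
out, the problem is much harder when the steady state is unknown,
which is the usual situation away from equilibrium. Also, the
physical reading of their theorem presupposes that a gas with
collisions has a transport diffusion coefficient, and that this
coefficient approaches the collisionless one at low density.

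The aim of this paper is to prove Fick's law for a gas with
collisions. We add to the model of~\cite{CPSV} the random binary
collisions which underlie Povzner's version of the Boltzmann
equation~\cite{Po} and Monte Carlo simulations of rarefied gases. No
kinetic or mean field limit is taken, and neither the interaction nor
the difference of the reservoir densities is assumed to be small. We
identify the limiting current, the density profile and the local
structure of the steady state. We then recover the Knudsen regime
and, up to constant factors, the Poiseuille regime from this one
particle system.

Most earlier results on Fick's law for interacting particles concern
lattice gases with reversible bulk dynamics. Gradient models were
treated in~\cite{ELS}. Kipnis, Landim and Olla~\cite{KLO} treated a
non-gradient model by the method of Varadhan~\cite{V}; for lattice
gases in a random medium see~\cite{FM,MO}. For systems with inertia
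there are results on harmonic chains with
noise~\cite{BO,KOS}, on equilibrium fluctuations under a sector
condition~\cite{OS}, and on a mechanical chain in the limit of rare
collisions~\cite{BP}. Steady states of particle systems close to ours
were studied in~\cite{CPW}, in a fixed domain and in the mean field
limit. Giunti, Gu and Mourrat~\cite{GGM} developed a quantitative
theory for reversible non-gradient diffusions with Poisson
equilibrium, and they name noise acting only on the velocities as a
difficult further case. We are not aware of an earlier proof of
Fick's law for a gas with free flight and momentum conserving
collisions at fixed density.

The main obstacle is that the noise does not move the particles. The
symmetric part of the generator has no spectral gap, and the
transport term is not controlled by it. Our first step is to consider
the law~$\mu_x$ of the other particles, weighted by the density of
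particles at a point~$x$ of the phase space. We show that the entropy
production controls the gradient of $x\mapsto\mu_x$ in the Hellinger
distance. This estimate replaces the one-block and two-block
estimates of~\cite{GPV}. Combined with a logarithmic cutoff, as in
Hopf's bound for the steady Navier--Stokes equations~\cite{Ho}, it
also bounds the density and the current. The second step is a
decomposition of the current of the kind introduced in~\cite{V}. We
obtain it by duality from a Liouville theorem, whose proof uses the
localization by averaged conditional expectations of~\cite{Gu,GGM}.

Let us be precise about the scope of the results. The collisions are
random, and their rate saturates when the number of neighbours
exceeds an arbitrary fixed level. The speeds are bounded above and
below, as in~\cite{CPSV}. Our tubes are smooth and have finite
horizon, which is more restrictive than in~\cite{CPSV}, and both
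reservoirs have positive density. We do not study the motion of a
tagged particle at positive density.

The model and the results are stated in Section~\ref{s_main}.
Section~\ref{s_prelim} contains the estimates on the steady state,
and Section~\ref{s_decomp} the decomposition of the current. The
theorems are proved in Section~\ref{s_proofs}.

\section{Notations and main results}
\label{s_main}

\subsection{Definitions of the random tube and of the dynamics}

Let $d\geq2$, let $\e$ be the first coordinate vector of~$\R^d$, and
let $\Xi\subset\R^{d-1}$ be a fixed ball. The random tube is an open
set $\omega\subset\R\times\Xi$ whose law~$\IP$ is invariant and
ergodic under the translation by~$\e$. This includes periodic tubes.
With a suitable unit of length, it also includes tubes which are
ergodic under all translations along the axis. We write
$\exip{\cdot}$ for the expectation with respect to~$\IP$. Throughout
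the paper we assume the following.

\medskip
\noindent\textbf{Condition G.} There are constants $r_0\in(0,1]$ and
$\ell_0<\infty$ such that, $\IP$-a.s.,
\begin{itemize}
\item[(i)] every point of $\partial\omega$ is touched by an open ball
of radius~$r_0$ contained in~$\omega$, and by one contained in the
complement of~$\omega$;
\item[(ii)] $\omega$ contains no segment longer than~$\ell_0$;
\item[(iii)] every cross-section is nonempty, and any two points
of~$\omega$ at axial distance at most~$1$ are joined in~$\omega$ by a
path of length at most~$\ell_0$.
\end{itemize}

Let $M$ be a rotation invariant probability measure on
$\{v\in\R^d:v_{\min}\leq|v|\leq1\}$, where $v_{\min}>0$. The case
$v_{\min}=1$ is that of~\cite{CPSV}. The state of a particle is
$x=(q,v)\in\XX:=\omega\times\mathop{\rm supp}M$, and we put
\[
 m(dx)=dq\,M(dv),\qquad \alpha(x)=q\cdot\e,\qquad \bar x=(q,-v).
\]
We use the cells $C_k=\{k\leq\alpha<k+1\}$ and the boxes
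$B_r=\{|\alpha|<r\}$ in~$\XX$. By Condition~G, $m(C_k)$ is bounded
above and below. The mean cross-section is $A=\exip{m(C_0)}$.

A particle moves with constant velocity until it touches the wall. It
then receives an independent velocity with law proportional to
$(v\cdot\mathbf n)_+M(dv)$, where $\mathbf n$ is the inner normal.
This defines the \emph{Knudsen billiard} $(X_t)$, with
semigroup~$p_t$. The measure~$m$ is invariant, and under~$m$ the
path $(\bar X_{t-s})_{s\leq t}$ has the same law as $(X_s)_{s\leq t}$;
cf.~\cite{CPSV1}.

A configuration $\eta$ is a locally finite set of particles. We write
$\eta+x$ and $\eta-x$ when a particle is added or removed. Fix a
range $a\in(0,1]$, a rate $\gamma\geq0$ and a saturation level
$n_0\geq2$, and put $\nu=\gamma n_0$. Two particles $x,y\in\eta$
collide at rate
\[
 c_{xy}(\eta)=\gamma\,\min(1,n_0/n_{xy})\,\ind\{|q_x-q_y|\leq a\},
\]
where $n_{xy}$ is the number of particles within distance~$a$ of
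their midpoint. A collision leaves the positions unchanged and
changes the two velocities according to a Markov kernel~$b$. This
kernel may depend on $q_x-q_y$, does not depend on the order of the
two particles, and is reversible with respect to $M\otimes M$.
Writing $\nabla_{xy}f$ for the change of $f(\eta)$ in the collision,
we set
\[
 Sf=\sum_{\{x,y\}\subset\eta}c_{xy}\int\nabla_{xy}f\,db,\qquad
 \Gamma(f,g)=\frac12\sum_{\{x,y\}\subset\eta}c_{xy}
 \int\nabla_{xy}f\,\nabla_{xy}g\,db,
\]
and $\Gamma(f)=\Gamma(f,f)$. We denote by $\Pi_\rho$ the law of the
Poisson process with intensity~$\rho m$, and by $\mu[f]$ the integral
of~$f$ with respect to a measure~$\mu$.

\begin{rem}
\label{r_examples}
The basic example is \emph{isotropic scattering}: $d=3$, all speeds
equal~$1$, and the two velocities are rotated about their sum by a
uniform angle. In another example $M$ is a truncated Maxwellian, and
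the particles collide elastically along their line of centres unless
this would produce a forbidden speed. Both rules conserve momentum
and energy. A bounded velocity dependent cross-section can be
included by allowing~$b$ to leave the velocities unchanged.
\end{rem}

\subsection{Gas of colliding particles and the transport diffusion
coefficient}

For an integer~$H$, consider the gas in $\XX_H=\{0<\alpha<H\}$. A
particle which reaches one of the two end sections is removed. New
particles enter through the left and the right sections according to
Poisson processes with intensities $\rho_-|v\cdot\e|\,M(dv)$ and
$\rho_+|v\cdot\e|\,M(dv)$, per unit area and unit time. This process
has a unique stationary law $Q=Q^\omega_H$
(Lemma~\ref{l_steady}). The current $J=J_H^\omega$ is the mean net
number of particles which leave through the right end per unit time.

The first result defines the transport diffusion coefficient. It also
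shows that the limits of a long tube and of a small density
difference can be taken together in any way.

\begin{theo}
\label{t_coeff}
There is a nonrandom continuous function $\DDD$ on $(0,\infty)$,
bounded away from~$0$ and~$\infty$, with the following property. For
$\IP$-almost all~$\omega$, every $\rho>0$, and any densities
$\rho_-\neq\rho_+$ which depend on~$H$ and tend to~$\rho$,
\[
 \lim_{H\to\infty}\frac{HJ^\omega_H}{\rho_--\rho_+}=A\,\DDD(\rho).
\]
\end{theo}

Our main result concerns the gas far from equilibrium. Put
$\Phi(\rho)=\int_0^\rho\DDD$, and define the profile~$\rho^*$ by
\[
 \Phi(\rho^*(r))=(1-r)\Phi(\rho_-)+r\Phi(\rho_+),\qquad r\in[0,1].
\]
It solves $(\DDD(\rho^*){\rho^*}')'=0$ with boundary values
$\rho_-$ and~$\rho_+$. The empirical density is the measure
$\varrho_H=(AH)^{-1}\sum_{x\in\eta}\delta_{\alpha(x)/H}$ on $[0,1]$.

\begin{theo}
\label{t_fick}
For $\IP$-almost all~$\omega$ and all fixed $\rho_-,\rho_+>0$, the
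following holds as $H\to\infty$.
\begin{itemize}
\item[(i)] The current obeys Fick's law:
\[
 HJ^\omega_H\to A\int_{\rho_+}^{\rho_-}\DDD(\rho)\,d\rho .
\]
\item[(ii)] Under $Q^\omega_H$, the measure $\varrho_H$ converges
weakly, in probability, to $\rho^*(r)\,dr$.
\item[(iii)] For every $r\in(0,1)$ and $n\geq1$, the total variation
distance between the restrictions of $Q_H^\omega$ and of
$\Pi_{\rho^*(r)}$ to $\{|\alpha-rH|<n\}$ tends to~$0$.
\end{itemize}
\end{theo}

\subsection{The Knudsen and Poiseuille regimes}

When $\gamma=0$ the current is proportional to $\rho_--\rho_+$, so
$\DDD$ is a constant, which we call~$\DDD_0$. For unit speeds,
Theorem~2.7 of~\cite{CPSV} gives $\DDD_0=\hat\sigma^2/2$, provided
that the billiard satisfies the quenched invariance principle with
variance~$\hat\sigma^2$ and that the tube satisfies the assumptions
of that paper. Thus $\DDD_0$ is then the Knudsen self-diffusion
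coefficient. Let
\[
 \lambda=\gamma\rho\,\big|\{q\in\R^d:|q|\leq a\}\big|
\]
be the mean collision frequency of a particle at density~$\rho$, away
from the walls and without saturation. In the next two theorems,
$c_0$ and $C_0$ are positive constants which depend only on $d$,
$\Xi$, $r_0$, $\ell_0$ and~$M$.

\begin{theo}
\label{t_knudsen}
For all $\rho>0$ we have
$|\DDD(\rho)-\DDD_0|\leq C_0(\sqrt\lambda+\lambda)$. In particular,
$\DDD(\rho)\to\DDD_0$ as $\rho\to0$.
\end{theo}

\begin{theo}
\label{t_poiseuille}
Consider isotropic scattering, and fix $\nu\geq2$. If $a$ is small
enough, $n_0$ is large enough and $\gamma=\nu/n_0$, then
\[
 c_0\lambda\leq\DDD(\rho)\leq C_0\lambda
 \qquad\text{whenever } 1\leq\lambda\leq\nu/2 .
\]
\end{theo}

In this range of densities the limiting current is comparable to
$\gamma a^3(\rho_-^2-\rho_+^2)$, which is the form of Poiseuille's law
for an isothermal gas. Since $\nu$ is arbitrary, $\DDD(\rho)$ can
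exceed~$\DDD_0$ by any factor. In particular, the profile in
Theorem~\ref{t_fick} is in general not linear.

\section{Some preliminary facts: entropy production and estimates on
the steady state}
\label{s_prelim}

Unless stated otherwise, the constants $c,C$ depend only on $d$,
$\Xi$, $r_0$, $\ell_0$, $M$ and~$\nu$. The constants in $O(\cdot)$
may depend on everything that is kept fixed.

By Condition~G~(i), after each reflection the billiard flies for a
time at least~$r_0$ with probability bounded below. So the number of
reflections in a bounded time has a geometric tail, uniformly in the
starting point. We also need a D\"oblin condition in continuous time.

\begin{lmm}
\label{l_coupling}
There are $t_0,r_1>0$ such that two billiards started at axial
distance at most~$2$ can be coupled to coincide at time~$t_0$ with
probability at least~$r_1$. For every~$R$ there are $T,p>0$ such
that, from any starting point, the billiard travels an axial
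distance~$R$ before time~$T$ with probability at least~$p$. The
constants do not depend on~$\omega$.
\end{lmm}

\pf Suppose that the first claim fails. Then there are tubes
$\omega^j$ and pairs of starting points for which every coupling
succeeds by time~$j$ with probability less than~$1/j$. By
Condition~G~(i), the walls are locally graphs with uniform $C^{1,1}$
bounds. After translating and passing to a subsequence, they converge
locally in~$C^1$ to the wall of a tube~$\omega$, which is connected
by~(iii). By~(ii), we may also assume that the places and times of
the first reflections of the two billiards converge.

Call a chord of~$\omega$ regular if it is transversal to the wall at
both ends. By Sard's theorem, applied to the radial projection, every
wall point is an end of a regular chord. Regularity is an open
condition, so the classes of points linked by chains of regular
chords are open and closed in the wall. There is only one class.
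Otherwise, by connectedness, some point of~$\omega$ would be
equidistant from one class and from the rest of the wall. A ball
in~$\omega$ would then touch both, and the points of contact would be
the ends of a regular chord.

Choose a regular chord $zz'$ which is not normal to the wall at~$z'$;
this can be achieved by moving~$z$ slightly. The distance from~$z$
has nonzero gradient along the wall at~$z'$, so the lengths of the
round trips from~$z$ to points near~$z'$ fill an interval. Join the
two limiting reflection points to~$z$ by chains, travelled at one
fixed admissible speed. By appending round trips to both chains, we
make them end at~$z$ at the same time~$T$. Near each chain, the
reflection points have a continuous positive density, and the map to
the final point and time is a submersion. Hence both laws of the
final point and time dominate a multiple of the surface measure times
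the Lebesgue measure near $(z,T)$. This persists in~$\omega^j$ for
large~$j$, with uniform constants, which is a contradiction. The
second claim follows in the same way, from a chain which leads to a
distant wall point. \qed

For $x\in\eta$ let $c^x_{yz}(\eta)=c_{yz}(\eta)-c_{yz}(\eta-x)$, where
the second term is~$0$ if $x\in\{y,z\}$. There is $\Lambda=C(d)\nu$
such that
\begin{equation}
\label{rates}
 \sum_{\{y,z\}\subset\eta}|c^x_{yz}|\leq\Lambda,\qquad
 \sum_{x\in\eta}|c^x_{yz}|\leq3c_{yz}.
\end{equation}
Indeed, $c_{yz}\leq\nu/n_{yz}$. For $x\notin\{y,z\}$, the quantity
$|c^x_{yz}|$ is at most $c_{yz}/(n_{yz}-1)$, and it vanishes unless
$x$ is counted in~$n_{yz}$. This gives the second bound. For the
first, cover the ball of radius~$2a$ around~$q_x$ by $C(d)$ sets of
diameter~$a/2$, and note that $n_{yz}$ is at least the number of
particles in a set which contains $y$ or~$z$. In particular, each
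particle collides at rate at most~$\Lambda$.

Let $\mm=\sum_{k\geq0}m^{\otimes k}/k!$ be the reference measure on
the finite configurations in~$\XX_H$.

\begin{lmm}
\label{l_steady}
The open gas has a unique stationary law~$Q$, and $Q\ll\mm$.
Under~$Q$, the number of particles and the number of events of any
kind in a unit of time have all moments.
\end{lmm}

\pf By~\eqref{rates} and Lemma~\ref{l_coupling}, there are $T,p>0$,
depending on~$H$, such that any given particle leaves before time~$T$
with probability at least~$p$, whatever the configuration. If $N'$
out of~$N$ initial particles survive, then
$\E (N')^j\leq(1-p)N^j$. The number of injected particles is Poisson,
so each power of~$N$ is a Lyapunov function. When $N$ is bounded, the
tube is empty at time~$T$ with probability bounded below. Hence the
empty configuration is a positive recurrent atom. The geometric bound
on the number of reflections holds also in the presence of
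collisions, and the moment bounds follow. Finally, the process started
from the empty configuration has an absolutely continuous law at all
times, since each mechanism of the dynamics preserves this property.
\qed

Write $Q=F\mm$. Let $\Sigma_w,\Sigma_-,\Sigma_+$ be the sets of states
arriving at the wall, at the left end and at the right end. Equip
their union~$\Sigma$ with the flux measure
$\sigma(dy)=|v\cdot\mathbf n|\,dq\,M(dv)$, and abbreviate
$F^y=F(\cdot+y)$. The forward equation of the process is
\begin{equation}
\label{forward}
 \sum_{x\in\eta}v_x\cdot\nabla_{q_x}F
 =SF+\sum_\pm\int_{\Sigma_\pm}(F^y-\rho_\pm F)\,\sigma(dy).
\end{equation}
For $y\in\Sigma_\pm$ the boundary condition is
$F^{\bar y}=\rho_\pm F$. For $y=(q,v)\in\Sigma_w$, $F^{\bar y}$ is the
$\sigma$-average of $F^{(q,\cdot)}$ over the arriving velocities.

These relations are understood along the characteristics, as usual
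for piecewise deterministic processes~\cite{Da}. A boundary event is
preceded by a free flight of positive duration. So, by
Lemma~\ref{l_steady}, the states just before such events have a finite
intensity which is absolutely continuous with respect to
$\mm\otimes\sigma$. The right side of~\eqref{forward} is thus
integrable, $F$ is absolutely continuous along almost every free
trajectory, and its limits at the boundary are the densities of these
intensities. Integration along trajectories gives Green's formula for
$\beta(F)$, for every Lipschitz~$\beta$ with $\beta(0)=0$.

For a function $f(x,\eta)$ put
$\hat f(\eta)=\sum_{x\in\eta}f(x,\eta-x)$. The measures
$\mu_x=F^x\mm$ satisfy
\begin{equation}
\label{campbell}
 Q[\hat f]=\int_{\XX_H}\mu_x[f(x,\cdot)]\,m(dx).
\end{equation}
We extend them to the whole tube by $\mu_x=\rho_-Q$ for $\alpha<0$ and
$\mu_x=\rho_+Q$ for $\alpha>H$. Let $\bar\mu_k$ be the average
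of~$\mu_x$ over~$C_k$. The same mean current crosses every section, so
\begin{equation}
\label{current}
 J=\int_{C_k}(v\cdot\e)\,\mu_x[1]\,m(dx),\qquad 0\leq k<H.
\end{equation}

The Hellinger distance between finite measures is given by
$\dH(\mu,\mu')^2=\int(\sqrt{d\mu}-\sqrt{d\mu'})^2$. Its square is
jointly convex, and it does not increase when a Markov kernel is
applied to both measures. Also,
\begin{equation}
\label{hell}
\begin{split}
 |\mu[f]-\mu'[f]|&\leq\dH(\mu,\mu')
 \big(\mu[f^2]^{1/2}+\mu'[f^2]^{1/2}\big),\\
 \big|\mu[f^2]^{1/2}-\mu'[f^2]^{1/2}\big|
 &\leq\|f\|_\infty\,\dH(\mu,\mu').
\end{split}
\end{equation}

We begin with the entropy balance.
\begin{lmm}
\label{l_entropy}
We have
\[
 \DD:=\int\Gamma(\sqrt F)\,d\mm
 +\int_\Sigma\dH(\mu_y,\mu_{\bar y})^2\,\sigma(dy)
 \leq J\log\frac{\rho_-}{\rho_+}.
\]
\end{lmm}

\pf Let $\beta(0)=0$, and let $\beta'$ be the logarithm truncated
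at~$\pm K$. Put $\beta(s|t)=\beta(s)-\beta(t)-\beta'(t)(s-t)$.
Multiply~\eqref{forward} by $\beta'(F)$ and apply Green's formula. On
the wall, $\beta'(F^{\bar y})(F^y-F^{\bar y})$ has integral zero.
Therefore
\begin{align*}
 &\int\Gamma(F,\beta'(F))\,d\mm
 +\iint_\Sigma\beta(F^y|F^{\bar y})\,d\sigma\,d\mm\\
 &\qquad=\sum_\pm\iint_{\Sigma_\pm}
 \big(\beta'(F)-\beta'(\rho_\pm F)\big)(F^y-\rho_\pm F)\,d\sigma\,d\mm.
\end{align*}
The integrands on the left are nonnegative and increase with~$K$. The
first factor on the right is bounded by $|\log\rho_\pm|$. In
particular, $F^y=0$ for almost all $y\in\Sigma_\pm$ where $F=0$, since
otherwise the left side would diverge. The net outflow through
$\Sigma_\pm$ is $\pm J$, so the right side tends to
$J\log(\rho_-/\rho_+)$ as $K\to\infty$. It remains to note that both
$(s-t)\log(s/t)$ and $s\log(s/t)-s+t$ are at least
$(\sqrt s-\sqrt t)^2$. \qed

The quantity $\DD$ involves only changes of the velocities. The next
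result shows that it also controls changes of position. Define
\[
 I_k=\iint_{(C_k\cup C_{k+1})^2}\dH(\mu_x,\mu_y)^2\,m(dx)\,m(dy),
 \qquad I=\sum_{k\in\mathbb Z}I_k .
\]

\begin{prop}
\label{p_hellinger}
We have $I\leq C\DD$.
\end{prop}

\pf Let $P_s$ be the semigroup of the open gas. The idea is that,
when $x$ moves along a billiard trajectory, $\mu_x$ nearly evolves
by~$P_s$.

Consider first a free flight $x_s=(q+sv,v)$ in~$\XX_H$, with
$0\leq s\leq t\leq t_0$. Evaluating~\eqref{forward} at $\eta+x_s$, we
see that $F^{x_s}$ solves the time dependent forward equation of the
open gas, with the same boundary conditions and with the
source~$R_{x_s}$, where
\[
 R_x(\eta)=(SF)(\eta+x)-(SF^x)(\eta)
 =\Big(\sum_{\{y,z\}}c^x_{yz}\int\nabla_{yz}F\,db\Big)(\eta+x).
\]
For almost every flight the source and the boundary fluxes are
integrable, by Lemma~\ref{l_steady}. Green's formula with the test
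function $P_{t-s}f$ gives, for bounded~$f$,
\begin{equation}
\label{duhamel}
 \mu_{x_t}[f]=\mu_{x_0}[P_tf]
 +\int_0^t\!\!\int R_{x_s}\,P_{t-s}f\,d\mm\,ds .
\end{equation}
Define
\[
 e(x)=\int\Big(\sum_{\{y,z\}}|c^x_{yz}|
 \int(\nabla_{yz}\sqrt F)^2db\Big)(\eta+x)\,\mm(d\eta)
\]
in~$\XX_H$, and $e=0$ outside. By~\eqref{rates}, $\int e\,dm\leq6\DD$.
Since $|\nabla F|\leq(\nabla\sqrt F)^2+2\sqrt F\,|\nabla\sqrt F|$, we
also get from~\eqref{rates} that
\begin{equation}
\label{source}
 \Big|\int R_xf\,d\mm\Big|\leq
 e(x)+2\big(\Lambda e(x)\mu_x[f^2]\big)^{1/2}
 \qquad\text{if }|f|\leq1 .
\end{equation}
Put $\mu'=\mu_{x_0}P_t$ and $E=\int_0^te(x_s)\,ds$. By
\eqref{duhamel}, \eqref{source} and Gronwall's lemma,
$\mu_{x_s}[P_{t-s}(f^2)]\leq C(\mu'[f^2]+E)$ for $s\leq t$. Using
\eqref{duhamel} and~\eqref{source} once more, together with
$(P_sf)^2\leq P_s(f^2)$, we obtain
\[
 \mu_{x_t}[f]-\mu'[f]\leq C\big(E+(E\mu'[f^2])^{1/2}\big).
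\]
Take $f=d(\mu_{x_t}-\mu')/d(\mu_{x_t}+\mu')$. The left side is then
at least $\mu'[f^2]$, and at least $\dH(\mu_{x_t},\mu')^2$. Hence
\begin{equation}
\label{flight}
 \dH(\mu_{x_t},\mu_{x_0}P_t)^2\leq C\int_0^te(x_s)\,ds .
\end{equation}
Outside~$\XX_H$ this is trivially true, because $QP_t=Q$.

Now let $X$ be a billiard path on $[0,t_0]$ in the infinite tube. The
measure $\mu_{X_s}$ jumps only when the path arrives at some
$y\in\Sigma$, and then it jumps from $\mu_y$ to~$\mu_{\bar y}$. Let
$\mathcal A(X)$ be $\int_0^{t_0}e(X_s)\,ds$ plus the sum of
$\dH(\mu_y,\mu_{\bar y})^2$ over these jumps. Choose $n_1$ such that
more than~$n_1$ reflections occur with probability at most~$r_1/4$.
For a path with at most~$n_1$ reflections, \eqref{flight}, the
contraction property and the triangle inequality give
\[
 \dH(\mu_{X_{t_0}},\mu_{X_0}P_{t_0})^2\leq C\mathcal A(X).
\]
Under the invariant measure~$m$, arrivals at~$\Sigma$ have
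intensity~$\sigma$. So the function
$\mathcal A^*(x)=\E[\mathcal A(X)\mid X_{t_0}=x]$ satisfies
$\int\mathcal A^*dm\leq C\DD$. Let $x,y\in C_k\cup C_{k+1}$. By time
reversal and Lemma~\ref{l_coupling}, paths ending at $x$ and at~$y$
can be coupled so that, with probability at least $r_1/2$, they have
the same starting point and at most~$n_1$ reflections each. Thus
$\dH(\mu_x,\mu_y)^2\leq C(\mathcal A^*(x)+\mathcal A^*(y))$ for almost
all $x,y$. Integrate and sum over~$k$. \qed

By convexity,
\begin{equation}
\label{cells}
 \dH(\bar\mu_k,\bar\mu_{k+1})^2+
 \int_{C_k\cup C_{k+1}}\dH(\mu_x,\bar\mu_k)^2\,m(dx)\leq CI_k .
\end{equation}
From now on $\Delta=\rho_--\rho_+$, and the constants may also depend
on an upper bound for $L=|\log(\rho_-/\rho_+)|$.

\begin{prop}
\label{p_apriori}
For $H\geq C$ and all~$k$,
\[
 c|\Delta|\leq H|J|\leq C|\Delta|,\qquad
 I\leq\frac{C\Delta^2}{\rho_-H},\qquad \bar\mu_k[1]\leq C\rho_-,
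\]
and $J$ has the sign of~$\Delta$.
\end{prop}

\pf In the first part of the proof the constants do not depend
on~$L$. We know that $I\leq C|J|L$, and Lemma~\ref{l_entropy} gives
$J\Delta\geq0$. Let $s_k=\bar\mu_k[1]^{1/2}$, so that
$s_{-1}=\sqrt{\rho_-}$ and $s_H=\sqrt{\rho_+}$. By \eqref{hell}
and~\eqref{cells}, $|s_{k+1}-s_k|\leq C\sqrt{I_k}$. Subtracting
$\bar\mu_k[1]$ from $\mu_x[1]$ in~\eqref{current}, we also get
$|J|\leq Cs_k\sqrt{I_k}$. Divide this by $k+1$ and sum over
$\eps H\leq k<H$, where $\eps\leq1/e$ and $\eps H$ is large. Hardy's
inequality gives $\sum_{k\geq0}(s_k-s_{-1})^2/(k+1)^2\leq CI$, and
therefore
\[
 |J|\log\frac1\eps\leq C\sqrt I\Big(\frac{\rho_-}{\eps H}+I\Big)^{1/2}
 \leq C_1\Big(\frac{|J|L\rho_-}{\eps H}\Big)^{1/2}+C_1L|J| .
\]
With $\log(1/\eps)=1+C_1L$ we obtain
$H|J|\leq C_1^2L\rho_-/\eps$. For bounded~$L$, the quantities
$L\rho_-$ and $|\Delta|$ are comparable. The upper bounds on $J$
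and~$I$ follow, and $s_k\leq s_{-1}+C\sqrt{HI}$ gives the bound on
$\bar\mu_k[1]$. The lower bound follows from
$(s_H-s_{-1})^2\leq CHI\leq CH|J|L$. \qed

We will use these estimates in the following form. Let
$\theta_k(x,\eta)$ be functions bounded by~$K$, which vanish unless
$x\in(C_k\cup C_{k+1})\cap\XX_H$ and satisfy
$\int\theta_k(x,\eta)\,m(dx)=0$. Then
\begin{equation}
\label{basic}
 \Big|\sum_kQ[\hat\theta_k]\Big|\leq C\sqrt I\,
 \Big(\sum_k\bar\mu_k\Big[\int\theta_k^2\,dm\Big]\Big)^{1/2}+CKI .
\end{equation}
Indeed, $\mu_x$ may be replaced by $\mu_x-\bar\mu_k$
in~\eqref{campbell}, after which one applies \eqref{hell},
\eqref{cells} and the Cauchy--Schwarz inequality.

Finally, we recall Stein's equation for the Poisson
process~\cite{BB}. Let $B$ be a bounded part of~$\XX$, and let $f$ be
a function of $\eta\cap B$ with $|f|\leq1$. Put
$D_xf(\eta)=f(\eta+x)-f(\eta)$. Let $T^\rho_t$ be the semigroup in
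which points are born in~$B$ with intensity~$\rho m$ and die at
rate~$1$. Since $D_xT^\rho_t=e^{-t}T^\rho_tD_x$, the function
$g_\rho(x,\cdot)=\int_0^\infty e^{-t}T^\rho_tD_xf\,dt$ satisfies
\begin{equation}
\label{stein}
 f-\Pi_\rho[f]=\hat g_\rho-\rho\int_Bg_\rho\,dm,\qquad
 |g_\rho|\leq2,\qquad|g_\rho-g_{\rho'}|\leq4m(B)|\rho-\rho'| .
\end{equation}

\section{On the decomposition of the current}
\label{s_decomp}

In this section we work in the infinite tube at a fixed density
$\rho>0$, and we write $\IE=\exip{\Pi_\rho[\cdot]}$. The constants may
depend on~$\rho$. All functions may depend on~$\omega$, and $\tau_k$
denotes the translation of all arguments by~$k\e$. Since the Poisson
process is mixing, $(\omega,\eta)$ is ergodic under~$\tau_1$. We
denote by~$M_x$ the average over the velocity of the particle~$x$.

Let $\Theta_n$ be the space of bounded functions $\theta(x,\eta)$
which vanish for $x\notin B_n$, depend on~$\eta$ only through
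$\eta\cap B_n$, and satisfy $\int\theta(x,\eta)\,m(dx)=0$. Put
$\Theta=\bigcup_n\Theta_n$ and
$\|\theta\|_\rho^2=\IE\int\theta^2dm$. With
$\iota_k=\ind_{C_k}/m(C_k)$, the current and the density gradient are
represented by
\[
 \theta^J=(v\cdot\e)\ind_{C_0},\qquad\theta^\nabla=\iota_1-\iota_0 .
\]

If $G$ is a bounded local function of~$\eta$, then $SG=\hat\theta$
for some $\theta\in\Theta$. Indeed, the function
$G_{xy}=\int\nabla_{xy}G\,db$ satisfies $M_xM_yG_{xy}=0$, so we may
take
\begin{equation}
\label{SG}
 \theta(x,\eta-x)=\frac12\sum_{y\in\eta-x}
 c_{xy}(\eta)\,(1-M_x)(1+M_y)G_{xy}(\eta).
\end{equation}
A \emph{product function} is a function
$G=\xi\prod_{x\in\eta}(1+g(x))$, where $\xi(\omega)$ is bounded,
$-1\leq g\leq0$, and $g$ vanishes outside some~$B_n$. The
semigroup~$P^0_t$ of independent billiards replaces $g$ by~$p_tg$.
Interpolating linearly between $g$ and~$p_tg$, and using
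$\int(p_tg-g)\,dm=0$, we see that $P^0_tG-G$ is also of the
form~$\hat\theta$. Let $\ZZ$ be the subspace of~$\Theta$ spanned by
\begin{itemize}
\item[(a)] the differences $\tau_1\theta-\theta$, $\theta\in\Theta$;
\item[(b)] all $\theta\in\Theta$ such that
$\hat\theta=P^0_tG-G+\int_0^tSP^0_sG\,ds$ for some product
function~$G$ and some $t\in[0,1]$.
\end{itemize}
Note that (b) includes all $\theta$ with $\hat\theta=0$. The elements
of~$\ZZ$ will not contribute to spatial averages in the steady state.

\begin{prop}
\label{p_decomp}
For all $\rho,\eps>0$ there are $\kappa\in\R$, $z\in\ZZ$ and
$\theta\in\Theta$, with $\theta=0$ for $x\notin C_0\cup C_1$, such
that
\[
 \theta^J=-\kappa\theta^\nabla+z+\theta,\qquad\|\theta\|_\rho<\eps .
\]
\end{prop}

\pf Call $\theta\in\Theta$ elementary if it is supported, in the
variable~$x$, in two adjacent cells. Every $\theta$ is a finite sum
of elementary functions~$\theta^i$, see~\eqref{split} below. The
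infimum of $\sum_i\|\theta^i\|_\rho$ over such representations is a
seminorm on~$\Theta$. By~(a), all the~$\theta^i$ can be moved to
$C_0\cup C_1$, so we have to show that $\theta^J$ lies in the closure
of $\ZZ+\R\theta^\nabla$. Let $\ell$ be a linear functional which is
bounded by the seminorm and vanishes on~$\ZZ$ and on~$\theta^\nabla$.
By the Hahn--Banach theorem, it suffices to prove that
$\ell(\theta^J)=0$. One may think of~$\ell$ as a stationary
perturbation of the equilibrium which has no mean density gradient.
Below, $n$ is an integer which tends to infinity.

\step{Step 1: sublinear growth.}
On bounded local functions $h(\omega,\eta)$, the map
$h\mapsto\ell(h\theta^\nabla)$ is continuous in~$L^2$. So it equals
$\IE[h\zeta]$ for some $\zeta\in L^2$, and $\IE\zeta=0$. For
$\theta\in\Theta_{4n}$ put $h_k=\int_{C_k}\theta\,dm$. Since
$\sum_kh_k=0$,
\begin{equation}
\label{split}
 \theta=\sum_k(\theta\ind_{C_k}-h_k\iota_k)
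 +\sum_kh_k\sum_{-4n\leq l<k}\tau_l\theta^\nabla .
\end{equation}
On the first sum, $|\ell|$ is at most $\sqrt{8n}\,\|\theta\|_\rho$. On
the second, $\ell$ equals
$\sum_k\IE[h_k\sum_{-4n\leq l<k}\tau_l\zeta]$. By the mean ergodic
theorem the inner sums have $L^2$-norm $o(n)$, uniformly in~$k$.
Hence $\ell(\theta)=\IE\int w\theta\,dm$ on~$\Theta_{4n}$, for
some~$w$ in the $L^2$-closure of~$\Theta_{4n}$ which satisfies
\begin{equation}
\label{w}
 \|w\|_\rho^2=o(n^3),\qquad\|w-M_xw\|_\rho^2\leq8n .
\end{equation}
The second bound holds because all $h_k$ vanish when $M_x\theta=0$.

\step{Step 2: $w$ is a gradient.}
For a function~$U$ of $\eta\cap B_{4n}$, let $\tilde DU(x,\eta)$ be
$U(\eta+x)$ minus its average over $x\in B_{4n}$. Mecke's formula
gives $\IE[U\hat\theta]=\rho\,\IE\int\tilde DU\,\theta\,dm$. On the
configurations with $k$ particles in~$B_{4n}$ we have
$\widehat{\tilde DU}=\NN U$, where $\NN=\sum_{i\leq k}(1-\mathsf A_i)$
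and $\mathsf A_i$ averages the $i$th particle over~$B_{4n}$. The
$\mathsf A_i$ are commuting projections. So, on functions of mean
zero, $\NN\geq1$ and $\NN^{-1}$ is a polynomial in~$\NN$.

Let $\theta\in\Theta_{4n}$ be supported on the configurations with
$k-1$ particles. Then $\theta'=\theta-\tilde D\NN^{-1}\hat\theta$ is
bounded and $\widehat{\theta'}=0$, so $\ell(\theta')=0$. This says
that $w=\tilde DU$ with $U=\NN^{-1}\hat w$, for each~$k$. Summing
over~$k$, we obtain
\begin{equation}
\label{U}
 \IE U^2\leq\rho\|w\|_\rho^2=o(n^3),\qquad
 \rho\,\ell(\theta)=\IE[U\hat\theta]\quad\text{for }
 \theta\in\Theta_{4n}.
\end{equation}

\step{Step 3: the equation for the potential.}
We use the Fock space representation~\cite{LP}. A function
$f\in L^2(\Pi_\rho)$ corresponds to the symmetric kernels
$f_k=\Pi_\rho[D_{x_1}\cdots D_{x_k}f]$, and
$\Pi_\rho[f^2]=\sum_k\frac{\rho^k}{k!}\int f_k^2\,dm^{\otimes k}$. The
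kernels of~$D_xf$ are $f_{k+1}(x,\cdot)$, and those of~$P^0_tf$ are
$p_t^{\otimes k}f_k$. The conditional expectation~$E_r$ given
$\eta\cap B_r$ multiplies $f_k$ by the indicator of~$B_r^k$. Singling
out the outermost variable of each kernel, we get
\begin{equation}
\label{clark}
 \rho\,\IE\int(E_{|\alpha(x)|}D_xf)^2\,m(dx)\leq\IE f^2 .
\end{equation}
Let $\mathbb D$ be the space with squared norm
$\IE f^2+\rho\,\IE\int(D_xf)^2dm$. This norm gives the additional
weight $1+k$ to the $k$th kernel, so $P^0_t$ is strongly continuous
on~$\mathbb D$.

Put $\EEE(f,g)=\IE\,\Gamma(f,g)$. If $\EEE'$ is a part of this form
in which both colliding particles lie in a spatial region~$B$, then
\begin{equation}
\label{form}
 \EEE'(f,f)\leq C\,\IE\int_B(D_xf-M_xD_xf)^2\,m(dx).
\end{equation}
Indeed, the mean of $(\nabla_{xy}f)^2$ is at most four times the
variance of~$f$ in the two velocities. By the Efron--Stein
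inequality, this variance is at most the sum of the two mean
one-velocity variances. Since the rates do not depend on the
velocities and $\sum_yc_{xy}\leq\Lambda$, Mecke's formula
gives~\eqref{form}. In particular, $\EEE$ is continuous
on~$\mathbb D$.

Let $u=E_{3n}U$. For $x\in B_{3n}$ and $y\in B_{4n}\setminus B_{3n}$,
\[
 D_xu=E_{3n}\big(w(x,\cdot)-w(y,\cdot)\big)+E_{3n}D_yU,
\]
so $u\in\mathbb D$ by~\eqref{clark}. By (b) and~\eqref{U}, for
$t\leq1$,
\begin{equation}
\label{mild}
 \IE[u(P^0_tG-G)]=\int_0^t\EEE(u,P^0_sG)\,ds
\end{equation}
for all product functions~$G$ supported in~$B_{2n}$. Their kernels
are $\xi e^{\rho\int g\,dm}g^{\otimes k}$. Replacing $g$ by~$sg$,
comparing powers of~$s$ and polarizing, we see that they span a dense
subspace of $E_{2n}\mathbb D$. Hence \eqref{mild} holds for all
$G\in E_{2n}\mathbb D$.

\step{Step 4: a Caccioppoli inequality.}
Following the localization of~\cite{Gu,GGM}, we take
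$G=\frac1n\int_n^{2n}E_ru\,dr$. Its kernels are $\chi u_k$, where
$\chi$ is the function of $\max_i|\alpha(x_i)|$ which equals~$1$ up
to~$n$, vanishes from~$2n$ on, and is linear between. Let $X$ consist
of $k$ independent billiards under the measure~$m^{\otimes k}$. Then
\begin{align*}
 \int u_k\,(p_t^{\otimes k}-1)(\chi u_k)\,dm^{\otimes k}
 &=\frac12\int(p_t^{\otimes k}\chi-\chi)\,u_k^2\,dm^{\otimes k}\\
 &\quad-\frac12\E\big[\chi(X_t)(u_k(X_0)-u_k(X_t))^2\big].
\end{align*}
We discard the last term for $k\geq2$. For $k=1$ we keep it, and set
\[
 \mathcal W_t=t^{-1}
 \exip{\E\big[\chi(X_t)(u_1(X_0)-u_1(X_t))^2\big]} .
\]
The function $t^{-1}(p_t^{\otimes k}\chi-\chi)$ is bounded by $1/n$
for all~$k$. Its limit as $t\to0$ depends only on the outermost
particle. So, dividing~\eqref{mild} by~$t$, we get by dominated
convergence
\[
 \EEE(u,G)+\frac\rho2\limsup_{t\to0}\mathcal W_t\leq
 -\frac{\rho}{2n}\,\IE\int_{B_{2n}\setminus B_n}
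 \mathop{\rm sgn}(\alpha)\,(v\cdot\e)\,(E_{|\alpha|}D_xu)^2\,m(dx).
\]
Symmetrize the integral under $x\mapsto\bar x$, and note that
$D_xu-D_{\bar x}u=E_{3n}(w(x,\cdot)-w(\bar x,\cdot))$. By \eqref{w},
\eqref{U} and~\eqref{clark}, the right side is at most
\[
 \frac Cn\,\|w-M_xw\|_\rho\,(\IE u^2)^{1/2}=o(n).
\]

To bound $\EEE(u,E_ru)$ from below, we classify the pairs by the
axial position~$s$ of their midpoint. Let $\EEE_r$ be the part
of~$\EEE$ with $|s|<r-1$. These collisions commute with~$E_r$, so they
contribute $\EEE_r(E_ru,E_ru)$, which is at least $\EEE_n(E_nu,E_nu)$
by Jensen's inequality. The pairs with $|s|>r+1$ do not
change~$E_ru$. By~\eqref{form}, applied to $u$ and to~$E_ru$, the
remaining pairs contribute at most
$C\,\IE\int_{||\alpha|-r|\leq2}(w-M_xw)^2dm$ in absolute value.
By~\eqref{w}, the average of this over $r\in[n,2n]$ is bounded. Thus
\begin{equation}
\label{cacc}
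 \EEE_n(E_nu,E_nu)=o(n),\qquad\limsup_{t\to0}\mathcal W_t=o(n).
\end{equation}

\step{Step 5: conclusion.}
Let $\hat\theta=Sf$, where $f$ is a fixed bounded local function, and
let $f^n=\sum_{|k|\leq n/2}\tau_kf$. A collision changes boundedly
many terms of this sum, so $\EEE(f^n,f^n)=O(n)$. By (a), \eqref{U}
and~\eqref{cacc},
\[
 n\rho\,|\ell(\theta)|\leq|\EEE_n(E_nu,f^n)|=o(n).
\]
Hence $\ell(\theta)=0$. This means that, for every~$n$, the right
side of~\eqref{mild} vanishes for all product functions, and so for
all $G\in E_{2n}\mathbb D$. Taking $G$ with only a first kernel, we
find that a single billiard satisfies
$\E[u_1(X_0)\mid X_t]=u_1(X_t)$ on $\{X_t\in B_{2n}\}$.

Take $t=t_0/l$ with $l$ a large integer. Given
$X_{t_0}\in B_{n/2}$, the values of $u_1(X_s)$ at the multiples
of~$t$ form a backward martingale, and $\chi=1$ along the path. By
the orthogonality of its increments,
\[
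 \exip{\E\big[\ind\{X_{t_0}\in B_{n/2}\}
 (u_1(X_0)-u_1(X_{t_0}))^2\big]}\leq t_0\mathcal W_t .
\]
Let $l\to\infty$, and couple the paths ending at two points of a cell
as in the proof of Proposition~\ref{p_hellinger}. This gives
\[
 \sum_{|k|\leq n/4}\Big\langle\iint_{C_k^2}(u_1(x)-u_1(y))^2\,
 m(dx)\,m(dy)\Big\rangle_{\!{}_\IP}=o(n).
\]
On the other hand,
$\ell(\theta^J)=\exip{\int_{C_k}(v\cdot\e)\,u_1\,dm}$ for each
such~$k$, so every term of the sum is at least $c\,\ell(\theta^J)^2$.
Therefore $\ell(\theta^J)=0$, and Proposition~\ref{p_decomp} is
proved. \qed

\section{Proofs of the results on transport diffusion}
\label{s_proofs}

For a bounded local function~$f$, the map $\rho\mapsto\Pi_\rho[f]$ is
Lipschitz, uniformly in~$\omega$. So, by Proposition~\ref{p_decomp},
for each integer $j\geq1$ we can cover $(0,\infty)$ by countably many
open intervals~$V$, and choose for each of them a decomposition
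\begin{equation}
\label{decomp}
 \theta^J=-\kappa^V\theta^\nabla+z^V+\theta^V,\qquad
 \|\theta^V\|_\rho<1/j\quad\text{for all }\rho\in V .
\end{equation}
We fix $\omega$ such that the ergodic theorem holds for $m(C_0)$ and
for all the functions $\Pi_\rho[\int(\theta^V)^2dm]$ with
rational~$\rho$. It then holds locally uniformly in~$\rho$.

\subsection{Proof of Theorem~\ref{t_coeff}}

Let $\delta=|\Delta|+|\rho_--\rho|$, and write $\|\cdot\|$ for the
total variation norm. By Proposition~\ref{p_apriori}, \eqref{hell}
and~\eqref{cells}, we have
$\int_{C_k}\|\mu_x-\rho Q\|\,dm\leq C\delta$ for every~$k$. If
$|f|\leq1$ and $f$ depends on $l$ cells of~$\XX_H$, then
\eqref{campbell} and~\eqref{stein} give
\begin{equation}
\label{near_eq}
 |Q[f]-\Pi_\rho[f]|\leq Cl\delta,\qquad
 |\bar\mu_k[f]-\rho\Pi_\rho[f]|\leq C(1+\rho l)\delta .
\end{equation}

Take $V\ni\rho$ and a large fixed~$n$. Apply $\tau_k$
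to~\eqref{decomp}, sum over the particles and over $n\leq k<H-n$, and
take the expectation under~$Q$. By~\eqref{current}, the left side
gives $(H-2n)J$. The gradient term gives
\[
 \kappa^V(\bar\mu_n[1]-\bar\mu_{H-n}[1])
 =\kappa^V\Delta+O(|\Delta|/\sqrt H).
\]
An element of type~(a) leaves two boundary terms, which are
$O(|\Delta|/\sqrt H)$ by~\eqref{basic}. An element of type~(b)
gives~$0$. Indeed, if $G$ is supported away from the ends, Duhamel's
formula for the process~$(\eta_t)$ reads
\begin{equation}
\label{dynkin}
 \E\Big[G(\eta_t)-P^0_tG(\eta_0)-\int_0^tSP^0_{t-s}G(\eta_s)\,ds
 \;\Big|\;\eta_0\Big]=0,
\end{equation}
and $Q$ is stationary. Finally, by \eqref{basic}, \eqref{near_eq} and
the ergodic theorem, the term $\theta^V$ gives at most
$(C/j+o(1))|\Delta|$. So
\[
 \limsup_{H\to\infty}\big|HJ/\Delta-\kappa^V\big|\leq C/j .
\]
Since $j$ is arbitrary, $HJ/\Delta$ has a limit $A\DDD(\rho)$, which
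depends neither on~$\omega$ nor on the sequences~$\rho_\pm$, and
\begin{equation}
\label{kappa}
 |A\DDD(\rho)-\kappa^V|\leq C/j\qquad\text{for all }\rho\in V .
\end{equation}
This shows that $\DDD$ is continuous. Proposition~\ref{p_apriori}
gives $c\leq\DDD\leq C$. \qed

\subsection{Proof of Theorem~\ref{t_fick}}

Now $\rho_-$ and $\rho_+$ are fixed, and the constants may depend on
them. Thus $I\leq C/H$ and $\bar\mu_k[1]\leq C$. The laws
of~$\varrho_H$ are tight on the locally compact space of finite
measures on $[0,1]$. It suffices to work along a subsequence on which
they converge to some law~$\PP$.

\begin{lmm}
\label{l_profile}
$\PP$-almost every measure has a density~$\varrho$ with
$\sqrt\varrho\in H^1[0,1]$, $\varrho(0)=\rho_-$ and
$\varrho(1)=\rho_+$. The energy
$\mathcal I=\int_0^1((\sqrt\varrho)')^2dr$ is $\PP$-integrable.
\end{lmm}

\pf By~\eqref{cells},
$\dH(\bar\mu_k,\bar\mu_l)^2\leq C(l-k)\sum_{k\leq i<l}I_i$ for $k<l$.
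So, along a further subsequence, the image of
$\bar\mu_{\lfloor rH\rfloor}$ under~$\varrho_H$ converges vaguely to a
measure~$\PP_r$, for every~$r$. We have $\PP_0=\rho_-\PP$ and
$\PP_1=\rho_+\PP$. By the lower semicontinuity of~$\dH$,
\begin{equation}
\label{H1}
 \sum_i\frac{\dH(\PP_{r_i},\PP_{r_{i+1}})^2}{r_{i+1}-r_i}\leq C
\end{equation}
for every partition of $[0,1]$. Apply~\eqref{campbell} to
$f(\varrho_H)\varrho_H[\phi]$, where $f$ is continuous with compact
support and $\phi\in C[0,1]$. With the ergodic theorem for~$m(C_k)$,
this gives $\PP(d\varrho)\,\varrho(dr)=\PP_r(d\varrho)\,dr$. Since
$r\mapsto\PP_r$ is continuous in total variation, every $\PP_r$ is
absolutely continuous with respect to~$\PP$, and $d\PP_r/d\PP$ is a
density $\varrho(r)$ of the measure~$\varrho$. By~\eqref{H1},
$\sqrt\varrho$ belongs to
$H^1([0,1];L^2(\PP))=L^2(\PP;H^1[0,1])$. \qed

A \emph{weight} is a function
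\[
 \Psi(r,\varrho)=\psi\big(r,\varrho[\phi_1(r,\cdot)],\ldots,
 \varrho[\phi_p(r,\cdot)]\big),
\]
where $\psi\in C_c^\infty((0,1)\times\R^p)$, the functions
$\phi_i(r,s)$ are smooth on $[0,1]^2$ and vanish for $s=0$ and $s=1$,
and $\phi_1(r,s)=\sin\pi s$. On the support of a weight, the mass of
every compact subset of $(0,1)$ is bounded. It follows that
$\partial_r\Psi$ is a weight. Let $\varrho^\eps$ be the convolution
of~$\varrho$ with a smooth probability density $K_\eps$ supported in
$[-\eps,\eps]$. If $h$ is smooth and $\eps$ is small, then
$\Psi\,h(\varrho^\eps(r))$ is also a weight. We abbreviate
$\Psi_k=\Psi(k/H,\varrho_H)$ and $R_k=\varrho_H^\eps(k/H)$.

\begin{lmm}
\label{l_local}
Fix $\eps$ and~$n$, and let $2\eps\leq k/H\leq1-2\eps$. The following
holds as $H\to\infty$, uniformly in $k$ and in the functions~$f$ with
$|f|\leq1$.
\begin{itemize}
\item[(i)] If adding a particle outside $\{|\alpha-k|<n\}$
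changes~$f$ by $O(1/H)$, then
$|\bar\mu_k[f]-Q[R_kf]|\leq C\sqrt\eps+o(1)$.
\item[(ii)] If $f$ depends only on the particles in
$\{|\alpha-k|<n\}$, and $\Psi$ is a weight or $\Psi=1$, then
$|Q[\Psi_k(f-\Pi_{R_k}[f])]|\leq Cn\|\Psi\|_\infty\sqrt\eps+o(1)$.
\end{itemize}
Moreover, $\bar\mu_k[\Psi_k]\to\PP[\varrho(r)\Psi(r,\varrho)]$ for
every weight, as $k/H\to r\in(0,1)$.
\end{lmm}

\pf By \eqref{campbell},
\[
 Q[R_kf]=\sum_l\frac{m(C_l)}{AH}\,K_\eps\Big(\frac{k-l}H\Big)\,
 \bar\mu_l[f]+O(1/H).
\]
The coefficients have sum $1+o(1)$, and
$\|\bar\mu_l-\bar\mu_k\|\leq C\sqrt\eps$ for $|k-l|\leq\eps H$. This
proves~(i). For~(ii), use~\eqref{stein} with $\rho=R_k$ and
$B=\{|\alpha-k|<n\}$, and put $f_x=\Psi_k\,g_{R_k}(x,\cdot)$. Adding a
particle changes $\Psi_k$ and~$R_k$ by $O(1/H)$. So the expectation
in~(ii) equals
\[
 \int_B\big(\mu_x[f_x]-Q[R_kf_x]\big)\,m(dx)+O(1/H).
\]
Replacing $\mu_x$ by $\bar\mu_k$ costs $O(H^{-1/2})$, and (i) applies
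to~$f_x$. For the last claim, apply~(i) to~$\Psi_k$, note that
$\varrho^\eps(r)\Psi$ is bounded and continuous, and let $\eps\to0$.
\qed

For $\theta\in\Theta$ define
\[
 L_H(\Psi,\theta)=\sum_kQ[\Psi_k\,\tau_k\hat\theta].
\]
The estimate~\eqref{basic} applies to such sums. Indeed, when $x$ is
at a bounded distance from~$C_k$, the value of $\Psi_k$ at $\eta+x$
does not depend on~$x$, up to an error $O(H^{-2})$. So $\Psi_k$ can be
included in~$\tau_k\theta$, with a total error $O(1/H)$. In
particular, $L_H(\Psi,\theta)=O(1)$. In the same way, let $W$ be a
bounded Lipschitz function of finitely many smooth linear statistics
of~$\varrho_H$, and let $\phi_k(\alpha)$ be uniformly bounded
functions. Then
\begin{equation}
\label{basicW}
 \Big|\sum_{0\leq k<H}Q\Big[W\sum_{x\in\eta\cap C_k}\phi_k\,
 v\cdot\e\Big]\Big|
 \leq C\Big(\frac1H\sum_{0\leq k<H}\|\phi_k\|_\infty^2\,
 \bar\mu_k[W^2]\Big)^{1/2}+o(1).
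\end{equation}

\begin{lmm}
\label{l_null}
For every weight~$\Psi$ and every $z\in\ZZ$, we have
$L_H(\Psi,z)\to0$.
\end{lmm}

\pf For $z=\tau_1\theta-\theta$, summation by parts gives
$L_H(\Psi,z)=-H^{-1}L_H(\partial_r\Psi,\theta)+O(1/H)$, which tends
to~$0$.

Let $z$ be of type~(b). Multiply~\eqref{dynkin}, written
for~$\tau_kG$, by $\Psi_k(\eta_0)$. By stationarity,
\[
 |L_H(\Psi,z)|\leq O(1)\sup_{s\leq1}\E\sum_k
 |\Psi_k(\eta_s)-\Psi_k(\eta_0)|\,(1+N_k(\eta_s)),
\]
where $N_k$ counts the particles within a fixed distance of~$C_k$,
and $k/H$ ranges over a compact subset of $(0,1)$. If some term of
the sum is nonzero, then $\sum_kN_k(\eta_s)=O(H)$, because the speeds
are bounded. Since the $\phi_i$ vanish at the ends,
$\Psi_k(\eta_s)$ has no jumps. Its time derivative is at most
$O(1/H)\,Y(\eta_s)$, where
\[
 Y=\sup_{r,i}|y_{r,i}|,\qquad
 y_{r,i}=\frac1H\sum_{x\in\eta}\partial_s\phi_i(r,\alpha/H)\,v\cdot\e .
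\]
So it suffices to show that $Q[Y]\to0$. The estimate~\eqref{basic},
applied as above, gives $Q[y\tanh y]=O(1/H)$ for each $y=y_{r,i}$;
here we use that removing a particle changes~$y$ by $O(1/H)$. Hence
$Q[|y|]\to0$. The Lipschitz constant of $r\mapsto y_{r,i}$ has bounded
mean, so $Q[Y]\to0$. \qed

The next result is the local form of Fick's law.
\begin{prop}
\label{p_fick}
For every weight~$\Psi$,
\[
 L_H(\Psi,\theta^J)\to
 -A\,\PP\Big[\int_0^1\Psi(r,\varrho)\,\Phi(\varrho)'(r)\,dr\Big].
\]
\end{prop}

\pf We may assume that $|\Psi|\leq1$. Fix~$j$, and choose a finite
smooth partition of unity $h_0,h_1,\ldots$ on $[0,\infty)$, such that
$h_0=0$ on $[1/j,j]$ and each other $h_i$ has compact support in one
of the intervals~$V$. Denote the corresponding terms
of~\eqref{decomp} by $\kappa^i,z^i,\theta^i$, and put $\kappa^0=0$,
$z^0=0$, $\theta^0=\theta^J$. With
$\Psi^i=\Psi\,h_i(\varrho^\eps(r))$ we have
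\[
 L_H(\Psi,\theta^J)=\sum_i\Big(-\kappa^iL_H(\Psi^i,\theta^\nabla)
 +L_H(\Psi^i,z^i)+L_H(\Psi^i,\theta^i)\Big).
\]
We let $H\to\infty$, then $\eps\to0$, and then $j\to\infty$. The
middle terms vanish by Lemma~\ref{l_null}.

Summation by parts, \eqref{campbell} and Lemma~\ref{l_local} give
\[
 L_H(\Psi^i,\theta^\nabla)
 =-\frac1H\sum_k\bar\mu_k[(\partial_r\Psi^i)_k]+o(1)
 \to\PP\Big[\int\Psi^i\varrho'\,dr\Big].
\]
By~\eqref{kappa}, $\sum_i\kappa^ih_i(\rho)$ converges boundedly to
$A\DDD(\rho)$ for every $\rho>0$, as $j\to\infty$. Also,
$\int|\varrho'|\,dr$ is $\PP$-integrable, and $\varrho'=0$ almost
everywhere on $\{\varrho=0\}$. So the first terms have the required
limit.

For the last terms put $f^i=\int(\theta^i)^2dm$. By~\eqref{basic} and
Jensen's inequality for the weights~$h_i$,
\[
 \Big|\sum_iL_H(\Psi^i,\theta^i)\Big|^2\leq\frac CH\sum_k\sum_i
 \bar\mu_k\big[\Psi_k^2\,h_i(R_k)\,\tau_kf^i\big]+o(1),
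\]
where $C$ does not depend on $j$ or~$\eps$. For $i\geq1$,
Lemma~\ref{l_local} allows us to replace the summand by
$Q[R_k\Psi_k^2h_i(R_k)\Pi_{R_k}[\tau_kf^i]]$. The error vanishes as
$H\to\infty$ and $\eps\to0$, since $\rho h_i(\rho)$ is bounded. On the
support of~$\Psi$, the functions of~$r$ which appear here are
uniformly Lipschitz for fixed~$\eps$. So the ergodic theorem allows us
to replace $\Pi_\rho[\tau_kf^i]$ by its mean
$\|\theta^i\|_\rho^2<j^{-2}$. For $i=0$ we use $f^0\leq C$ and the
last claim of Lemma~\ref{l_local}. After the first two limits, the
right side is therefore at most
\[
 C\,\PP\Big[\int_0^1\varrho\,
 \big(j^{-2}+\ind\{\varrho\notin[1/j,j]\}\big)\,dr\Big],
\]
which tends to~$0$ as $j\to\infty$. \qed

\noindent\textit{Proof of Theorem~\ref{t_fick}.}
We first prove~(ii), using the monotonicity of the diffusion equation
in~$H^{-1}$. Put
\[
 e_l(r)=\sqrt2\sin l\pi r,\qquad
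 a_l(\varrho)=\varrho[e_l]-\int\rho^*e_l\,dr,\qquad
 V_p=\sum_{l\leq p}\frac{a_l^2}{(l\pi)^2},
\]
and let $\psi\geq0$ be smooth with compact support. The function
$\int_0^{V_p(\varrho_H)}\psi$ is bounded, and it is absolutely
continuous in time. Its derivative has mean zero, that is,
\[
 Q\Big[\sum_{x\in\eta}\Psi(\alpha/H,\varrho_H)\,v\cdot\e\Big]=0,
 \qquad
 \Psi(r,\varrho)=\psi(V_p)\sum_{l\leq p}\frac{a_l\,e_l'(r)}{(l\pi)^2}.
\]
For $\phi\in C_c^\infty(0,1)$, the function $\phi\Psi$ is a weight.
By~\eqref{basicW}, the last expectation differs from
$L_H(\phi\Psi,\theta^J)$ by $O(\|1-\phi\|_{L^2})+o(1)$. Letting
$\phi\uparrow1$ in Proposition~\ref{p_fick}, we get
$\PP[\int\Psi\,\Phi(\varrho)'\,dr]=0$. The function $\Phi(\rho^*)$ is
affine and agrees with $\Phi(\varrho)$ at both ends. So integration by
parts gives
\[
 \PP\Big[\psi(V_p)\sum_{l\leq p}a_l
 \int_0^1e_l\,\big(\Phi(\varrho)-\Phi(\rho^*)\big)\,dr\Big]=0 .
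\]
By Bessel's inequality, the integrand is $O(1+\int\varrho^2dr)$,
uniformly in~$p$. It vanishes unless $\varrho[e_1]=O(1)$. Since
$\varrho(r)\leq C+2\mathcal I\min(r,1-r)$, we then have
$\int\varrho^2dr=O(1+\mathcal I)$. So we may let $p\to\infty$ by
dominated convergence, and obtain
\[
 \PP\Big[\psi(V_\infty)\int_0^1(\varrho-\rho^*)
 \big(\Phi(\varrho)-\Phi(\rho^*)\big)\,dr\Big]=0 .
\]
As $\Phi$ is strictly increasing and $\psi$ is arbitrary,
$\varrho=\rho^*$ almost surely. This proves~(ii). Part~(iii) follows
from~(ii) and from Lemma~\ref{l_local}~(ii) with $\Psi=1$.

For~(i), we must exclude that rare configurations with very many
particles carry a part of the mean current. Let
$W=\psi(\varrho_H[e_1])$, where now $\psi\in C_c^\infty(\R)$ takes
values in $[0,1]$ and equals~$1$ at $\int\rho^*e_1\,dr$. Given
$\eps>0$, choose $\phi\in C_c^\infty(0,1)$ with $\int\phi\,dr=1$ and
$0\leq\phi(r)\leq\eps/r$. By~\eqref{current},
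\[
 HJ+o(1)=\sum_k\phi(k/H)\,Q[W\tau_k\hat\theta^J]
 +\sum_k\phi(k/H)\,Q[(1-W)\tau_k\hat\theta^J].
\]
By Proposition~\ref{p_fick} and~(ii), the first sum tends to
$A(\Phi(\rho_-)-\Phi(\rho_+))$. For the second, put
$b_k=\bar\mu_k[(1-W)^2]^{1/2}$. Then $|b_{k+1}-b_k|\leq C\sqrt{I_k}$
by~\eqref{hell}, and $b_{-1}\to0$ by~(ii). By~\eqref{basicW} and
Hardy's inequality, the square of the second sum is at most
\[
 C\eps^2H\sum_{k\geq0}\frac{(b_k-b_{-1})^2}{(k+1)^2}+o(1)
 \leq C\eps^2HI+o(1)\leq C\eps^2+o(1).
\]
Since $\eps$ is arbitrary, this proves~(i). \qed

\subsection{Proof of Theorems~\ref{t_knudsen}
and~\ref{t_poiseuille}}

We compute $\DDD=\DDD(\rho)$ from Theorem~\ref{t_coeff}, with
$\rho_+=\rho$ and $\Delta=H^{-4}$. The estimates which led
to~\eqref{near_eq}, with $l=H$, give
\begin{equation}
\label{very_near}
 \int_{\XX_H}\|\mu_x-\rho\Pi_\rho\|\,m(dx)=O(H^{-2}),
\end{equation}
where $\Pi_\rho$ is now restricted to~$\XX_H$. Let
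$G=\sum_{x\in\eta}g(x)$, with $g$ bounded uniformly in~$H$. By the
reversibility of the collisions and the Cauchy--Schwarz inequality,
\[
 |Q[SG]|=\Big|\int\Gamma(F,G)\,d\mm\Big|
 \leq2\big(\DD\,Q[\Gamma(G)]\big)^{1/2}.
\]
Lemma~\ref{l_entropy} gives $\DD\leq J\Delta/\rho$. Together with
\eqref{campbell} and~\eqref{very_near}, this yields
\begin{equation}
\label{QSG}
 |Q[SG]|^2\leq\frac{(4A\DDD+o(1))\Delta^2}{\rho H}
 \big(\Pi_\rho[\Gamma(G)]+O(H^{-2})\big).
\end{equation}
Also, since $c_{xy}\leq\gamma$,
\begin{equation}
\label{GammaG}
 \Pi_\rho[\Gamma(G)]\leq C_0\rho\lambda\int_{\XX_H}(g-M_xg)^2\,dm .
\end{equation}

\medskip
\noindent\textit{Proof of Theorem~\ref{t_knudsen}.}
Let $g(x)$ be the probability that a billiard started at~$x$ leaves
$\XX_H$ through the right end. Free flights and reflections do not
change the mean of~$G$. An exit on the left does not change~$G$, and
an exit on the right decreases it by~$1$. The effect of the injections
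does not depend on the collisions. By stationarity, it follows that
$J=J^0+Q[SG]$, where $J^0$ is the current for $\gamma=0$.

For the gas with $\gamma=0$, $\rho_-=1$ and $\rho_+=2$, time reversal
gives $\mu_x[1]=1+g(\bar x)$. Proposition~\ref{p_apriori}, applied to
this gas, shows that $\int(g-M_xg)^2dm\leq C_0/H$. By \eqref{QSG}
and~\eqref{GammaG}, we obtain $(\DDD-\DDD_0)^2\leq C_0\lambda\DDD$.
Since $\DDD_0\leq C_0$, the theorem follows. \qed

\noindent\textit{Proof of Theorem~\ref{t_poiseuille}.}
The upper bound follows from Theorem~\ref{t_knudsen}. For the lower
bound we use the balance of momentum. Concatenate the paths given by
Condition~G~(iii) and push them inwards along the normals. This gives
a curve through the whole tube, at distance at least $r_0/2$ from the
wall and with bounded length in each cell. Mollifying its tangent
measure, we get a smooth divergence free field~$Y$ with bounded
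derivatives. It has flux~$1$ through each cross-section and vanishes
within distance $r_0/4$ of the wall. Assume that
$a\leq\min(r_0/8,1/\nu)$.

Let $\phi(\alpha)$ equal~$1$ on $[2,H-2]$, vanish outside $[1,H-1]$,
and be linear between. Put
\[
 G=\sum_{x\in\eta}\phi\,Y(q)\cdot v,\qquad
 f(x)=\phi\;v\cdot\nabla Y(q)\,v,\qquad G'=\sum_{x\in\eta}f(x).
\]
Reflections, exits and injections do not change~$G$. Its stationarity
gives
\[
 \int\phi'\,(v\cdot\e)(Y\cdot v)\,\mu_x[1]\,m(dx)+Q[G']+Q[SG]=0 .
\]
In the two cells where $\phi'\neq0$, the function $\mu_x[1]$ differs
from $\rho_-$ or~$\rho_+$ by $O(\Delta/\sqrt H)$ in~$L^1$. So the
integral equals $\Delta/3+o(\Delta)$. Since momentum is conserved, a
collision changes~$G$ by at most $C_0a$. Thus \eqref{QSG}
and~\eqref{GammaG} give
\begin{equation}
\label{two}
 |Q[SG]|\leq(C_0a\sqrt{\lambda\DDD}+o(1))\Delta,\qquad
 |Q[SG']|\leq(C_0\sqrt{\lambda\DDD}+o(1))\Delta .
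\end{equation}

It remains to express $G'$ through~$SG'$. As $Y$ is divergence free,
$f$ is a traceless quadratic form in~$v$. For any such form~$h$ and
for isotropic scattering $(v,w)\mapsto(v',w')$,
\begin{equation}
\label{eigen}
 \iint\big(h(v')+h(w')-h(v)-h(w)\big)\,db\,M(dw)=-\tfrac12h(v).
\end{equation}
To see this, let $s$ and $u$ be the unit vectors along $v+w$ and
$v-w$, and let $t=|v-w|^2/4$, which is uniform on $[0,1]$. The mean
change in the collision is $-t\,(h(s)+2h(u))$. Averaging over the
rotations about~$v$ replaces $h(s)$ by $\frac{2-3t}2h(v)$ and $h(u)$
by $\frac{3t-1}2h(v)$. The result is $-\frac32t^2h(v)$, whose mean is
$-\frac12h(v)$.

Let $\theta$ be the function~\eqref{SG} for~$G'$, plus
$\lambda f/2$. Then $SG'+\frac\lambda2G'=\hat\theta$ and
$M_x\theta=0$. Suppose for a moment that the rates are not saturated.
Under~$\Pi_\rho$, the variable $\theta(x,\cdot)$ then has mean at most
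$C_0\lambda a$ in absolute value, by~\eqref{eigen}, and variance at
most $C_0\gamma\lambda\leq C_0\nu^2/n_0$. The mean number of particles
in a ball of radius~$a$ is $\lambda/\gamma\leq n_0/2$. So, by
Chebyshev's inequality, saturation changes $\theta(x,\cdot)$ by a
variable with second moment at most $C_0\nu^2/n_0$. By \eqref{basic}
and~\eqref{very_near},
\[
 |Q[\hat\theta]|\leq\big(C(a+n_0^{-1/2})+o(1)\big)\Delta,
\]
where $C$ depends on~$\nu$ but not on $a$ or~$n_0$. We insert
$G'=\frac2\lambda(\hat\theta-SG')$ in the momentum balance, and
use~\eqref{two} and $a\leq1/\lambda\leq1$. This gives
\[
 \frac13\leq C_0\sqrt{\DDD/\lambda}+C(a+n_0^{-1/2}).
\]
For small~$a$ and large~$n_0$ the last term is at most $1/6$, and
then $\DDD\geq c_0\lambda$. \qed

\end{document}
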